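\documentclass[12pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theoremmain}{Theorem}
\newtheorem{cormain}[theoremmain]{Corollary}
\renewcommand{\thetheoremmain}{\Alph{theoremmain}}

\def\eps{\varepsilon}
\def\Ri{\mathcal R}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\M{\mathscr M}
\def\PR{\mathscr P}
\def\D{\mathscr D}
\def\cat{\mathrm{CAT}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\sd{\operatorname{sd}}
\def\Wh{\operatorname{Wh}^{\mathrm{Diff}}}
\def\hAut{\operatorname{hAut}}

\title[The Moduli Space of Spaces with Curvature $\leq\kappa$]{Simple-Homotopy Reconstruction and the Moduli Space\\ of Spaces of Curvature Bounded Above}
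\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which topological information survives Gromov--Hausdorff deformations of compact geodesic spaces under an upper curvature bound, with no restriction on dimension. Two such spaces can be deformed into each other if and only if they are simple homotopy equivalent, and the Vietoris--Rips complex of a close finite sample recovers this complete invariant. More generally, we prove that the space of all these shapes is weakly homotopy equivalent to the space of Euclidean sets of positive reach. Thus every continuous family of singular shapes can be smoothed, uniquely up to deformation and stabilization. Consequently, the moduli space is governed by Waldhausen's smooth Whitehead space. For example, the space of contractible compact $\cat(1)$ spaces is simply connected, with $\pi_2=\Z/2$ and $\pi_4=\Z$.
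\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Shape reconstruction seeks to recover the topology of a hidden space $X$ from a sample $S$ that is close to it in the Gromov--Hausdorff distance $d_{GH}$. Only features that are stable under perturbation of $X$ can be recovered. Komendarczyk, Majhi and Tran \cite{KMT} studied this problem for compact geodesic spaces of curvature $\leq\kappa$. This class contains graphs, polyhedra, cusped Euclidean shapes of vanishing reach, and infinite-dimensional spaces. They proved that the homotopy type is stable, and that a Vietoris--Rips complex $\Ri_\beta(S)$ recovers it.

The homeomorphism type is not stable, as $X\times[0,t]$ shows when $t\to0$. This leaves the question of exactly which invariants are stable. We answer it for single spaces and for continuous families of spaces.

We write $X\simeq_sY$ for simple homotopy equivalence of compact ANRs. It means that $X\times Q$ and $Y\times Q$ are homeomorphic, where $Q$ is the Hilbert cube. The scale $\Delta(X)$ below is that of \cite{KMT}; see \eqref{eq:Delta}.

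\begin{theoremmain}[Latschev's Theorem up to Simple Homotopy]\label{thm:rips}
Let $X$ be a compact geodesic space of curvature $\leq\kappa$, let $\xi\in(0,\frac1{50}]$, and let $0<\beta<\frac{\Delta(X)}{1+2\xi}$. If a finite metric space $S$ is $(\xi\beta,\beta)$-Gromov--Hausdorff close to $X$, then $\Ri_\beta(S)\simeq_sX$. In particular, for two such spaces $X$ and $X'$,
\[
d_{GH}(X,X')<\tfrac1{52}\min\{\Delta(X),\Delta(X')\}\quad\Rightarrow\quad X\simeq_sX'.
\]
\end{theoremmain}

For example, the lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent, but no $\cat(1)$ metrics on them are closer than $\pi/208$. The next theorem shows that no finer invariant is stable.

\begin{theoremmain}[Deformation Classes]\label{thm:components}
Let $X,X'$ be compact geodesic spaces of curvature bounded above. Then $X\simeq_sX'$ if and only if, for some $K$, they are joined by a Gromov--Hausdorff continuous path of compact geodesic $\cat(K)$ spaces.
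\end{theoremmain}

A flag complex is $\cat(1)$ in its all-right spherical metric \cite[II.5.18]{BH}. So in Theorem~\ref{thm:rips} the shape $X$ can be \emph{deformed into} $\Ri_\beta(S)$ while the curvature stays bounded above.

Theorem~\ref{thm:components} describes the components of a moduli space, and our main result describes its whole weak homotopy type. Every compact metric space embeds isometrically in the Banach space $V$ of continuous functions on $Q$. Let $\M_\kappa$ be the set of compact subsets of $V$ that are geodesic and $\cat(\kappa)$ in the restricted metric, with the Hausdorff distance. Give $\M=\bigcup_\kappa\M_\kappa$ the direct limit topology. By dilation, $\M_\kappa\subset\M$ is a weak equivalence for every $\kappa>0$. The space $\M$ classifies continuous families of spaces with a common upper curvature bound (Lemma~\ref{lem:embed}).

Let $\PR_m$ be the set of compact connected subsets of the closed ball of radius $m$ in $\R^m$ that have reach $\geq1/m$, again with the Hausdorff distance. Let $\PR=\bigcup_m\PR_m$ be the direct limit. Passing to the induced length metric defines a map $j\colon\PR\to\M$ (Section~\ref{S:length}).

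\begin{theoremmain}[Smoothing Theorem]\label{thm:main}
The map $j\colon\PR\to\M$ is a weak homotopy equivalence. It also induces a bijection of homotopy classes $[B,\PR]\to[B,\M]$ for every compact metrizable $B$.
\end{theoremmain}

Sets of positive reach can in turn be replaced by smooth domains. Thus families of $\cat(\kappa)$ spaces, whose members may branch, collapse and change dimension, have the same deformation theory as stabilized bundles of smooth Euclidean domains. Differential topology then gives the following description. Here $\Wh$ is Waldhausen's smooth Whitehead space, and $\hAut(X)$ is the monoid of self homotopy equivalences of $X$.

\begin{theoremmain}[Homotopy Type of the Moduli Space]\label{thm:K}
For $X\in\M$, let $\M(X)\subset\M$ consist of the spaces homotopy equivalent to $X$. Up to weak equivalence, there is a fibration
\[
\Omega\Wh(X)\longrightarrow\M(X)\longrightarrow B\hAut(X).
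\]
In particular, the space of contractible members of $\M_1$ is weakly equivalent to $\Omega\Wh(*)$. It is connected, and
\[
\pi_1=0,\qquad\pi_2=\Z/2,\qquad\pi_3=0,\qquad\pi_4=\Z.
\]
For $k>0$, the group $\pi_k$ has rank one if $4$ divides $k$, and rank zero otherwise.
\end{theoremmain}

The \emph{smooth} Whitehead space appears even though the shapes have no smooth structure. Its PL analogue is contractible for $X=*$. One consequence is that Berestovskii's theorem, by which every finite polyhedron carries a $\cat(1)$ metric, fails for bundles.

\begin{cormain}[Obstruction to Fiberwise Curvature Bounds]\label{cor:bundle}
If a Hurewicz fibration over a finite complex carries a continuous fiberwise metric with compact geodesic $\cat(\kappa)$ fibers and compact total space, then it is fiber homotopy equivalent to a bundle of compact smooth manifolds. There is a bundle of compact topological manifolds over $S^3$ whose fiber admits a $\cat(1)$ metric, but which carries no such fiberwise metric for any $\kappa$.
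\end{cormain}

The key construction is a finite-dimensional \emph{model} of a $\cat(1)$ space $X$. We take the region below the graphs of finitely many concave functions on the cone $C(X)$, and remove a convex set from it. The result lies in $C(X)\times\R^m$. Collapsing the Euclidean factor leads back to $X$, while collapsing the cone leads to a set of positive reach in $\R^m$. The ambient space is $\cat(0)$ at every scale, which keeps the curvature bounded during both collapses. The bound we obtain depends on the spaces being deformed, and not on $\kappa$ alone.

\subsection{Background on Latschev's Theorem}
Hausmann \cite{Hau} and Latschev \cite{Lat} showed that Vietoris--Rips complexes recover the homotopy type of a closed Riemannian manifold. Majhi \cite{Maj} made this quantitative by placing circumcenters at the vertices of a barycentric subdivision. In \cite{KMT} the method was extended to curvature $\leq\kappa$, for $\xi\leq\frac1{14}$. More recently, Oudot and Waas \cite{OW} obtained persistent versions, and Komendarczyk \cite{Kom} treated spaces with centers. These results concern the homotopy type. Theorem~\ref{thm:rips} reaches the simple homotopy type over the range of scales of \cite{KMT}, at the price of a smaller $\xi$. Lemma~\ref{lem:ball} adapts the circumcenter argument of these papers.

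\subsection{Related works on stability and moduli}
Homotopy stability in bounded dimension is due to Petersen \cite{Pet}. Lytchak and Nagano \cite{LN} proved homeomorphism stability for convergent Riemannian manifolds with curvature bounded above and injectivity radius bounded below. By Ferry \cite{Fer}, a sufficiently well controlled homotopy equivalence to a fixed compact ANR is simple. The new point in the stability part of Theorem~\ref{thm:rips} is therefore its uniform threshold. Gromov--Hausdorff deformations of manifolds with a fixed contractibility function were studied in \cite{DFW}, and moduli of singular metrics with lower Ricci bounds in \cite{MN}.

The relation between families of polyhedra or manifolds and Whitehead spaces comes from Hatcher \cite{Hat}, Waldhausen \cite{Wal82} and \cite{WJR}; see also \cite{DWW}. Our passage from Theorem~\ref{thm:main} to Theorem~\ref{thm:K} follows this classical circle of ideas. Section~\ref{S:convex} builds on work of Federer \cite{Fed}, Lytchak \cite{Lyt}, and Alexander and Bishop \cite{AB06,AB10} on almost convex subsets.

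\section{Preliminaries}
All spaces are non-empty. Unless stated otherwise, a geodesic is a shortest path parametrized on $[0,1]$ with constant speed. Induced length metrics are denoted by $d^L$.

\subsection{Spaces of Curvature Bounded Above}
Let $X$ be a compact geodesic space of curvature $\leq\kappa$. A subset is \emph{convex} if any two of its points are joined by a unique geodesic of $X$, and this geodesic lies in the subset. Let $\rho(X)$ be the supremum of the $r$ such that all balls of radius $<r$ are convex, and put
\begin{equation}\label{eq:Delta}
\Delta(X)=\min\Bigl\{\rho(X),\frac{\pi}{4\sqrt\kappa}\Bigr\},
\end{equation}
omitting the second term if $\kappa\leq0$. Closed balls of radius $<\Delta(X)$ are $\cat(\kappa)$. If $\kappa>0$ and geodesics of length $<\pi/\sqrt\kappa$ are unique, then $X$ is $\cat(\kappa)$. In particular, $X$ is always $\cat(K)$ for some $K$. See \cite[II.4]{BH} for these facts. Also, $X$ is an ANR \cite{Kra}.

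\begin{lemma}[Jung's Estimate, {\cite{LS}, \cite[Lemma 3.4]{KMT}}]\label{lem:jung}
Let $D\subset X$ be a closed ball of radius $<\Delta(X)$. Each finite $A\subset D$ with $\diam A<\Delta(X)$ has a unique circumcenter $c(A)\in D$, and $d(c(A),c(A'))\leq\frac34\diam A$ for all non-empty $A'\subset A$.
\end{lemma}

If $X$ is $\cat(1)$, its Euclidean cone $C(X)$ is $\cat(0)$ \cite[II.3.14]{BH}. We write points of the cone as $y=rx$, identify $x$ with $1x$, and put
\[
|rx|=r,\qquad\langle rx,r'x'\rangle=rr'\cos\min\{\pi,d(x,x')\}.
\]
The cone metric is given by $d_C(y,y')^2=|y|^2+|y'|^2-2\langle y,y'\rangle$. A geodesic $\gamma$ of $C(X)$ either passes through the tip, or lies in the flat sector over a geodesic of $X$ of length $<\pi$. In both cases
\begin{equation}\label{eq:norm}
|\gamma(t)|^2=(1-t)|\gamma(0)|^2+t|\gamma(1)|^2-t(1-t)\,d_C(\gamma(0),\gamma(1))^2.
\end{equation}
Together with the $\cat(0)$ inequality, this shows that $\langle\,\cdot\,,y'\rangle$ is concave.

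\begin{theorem}[Alexander--Bishop \cite{AB06}]\label{thm:AB}
Let $E$ be a subset of a $\cat(0)$ space that is complete in $d^L$. Suppose that $d^L-d\leq\frac{A^2}{24}d^3+o(d^3)$ uniformly for nearby points of $E$. Then $(E,d^L)$ has curvature $\leq A^2$ and injectivity radius $\geq\pi/A$.
\end{theorem}

\subsection{Vietoris--Rips Complexes and Simple Homotopy}
The simplices of $\Ri_\beta(S)$ are the finite subsets of $S$ of diameter $<\beta$. Following \cite{KMT}, we call $S$ and $X$ \emph{$(\eps,\beta)$-Gromov--Hausdorff close} if there is a correspondence between them with
\[
\min\{d_X(x,x'),d_S(s,s')\}\leq\beta\quad\Rightarrow\quad|d_X(x,x')-d_S(s,s')|\leq2\eps
\]
for all corresponding pairs $(x,s)$ and $(x',s')$. This holds if $d_{GH}(X,S)<\eps$.

\begin{theorem}[Chapman, Edwards, West; see \cite{Cha}]\label{thm:CE}
Finite complexes $X,Y$ are simple homotopy equivalent if and only if $X\times Q\cong Y\times Q$. If a surjective map $X\to Y$ of compact ANRs has contractible fibers, then it is a homotopy equivalence and $X\times Q\cong Y\times Q$.
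\end{theorem}

\subsection{Families of Metric Spaces}
Throughout, $B$ is compact and metrizable.

\begin{definition}[Family]
A \emph{family} $\{X_b\}$ over $B$ consists of a compact metrizable space $T$, a continuous open surjection $T\to B$ with fibers $X_b$, and a continuous function $d$ on $T\times_BT$ that is a metric on each fiber. It is a \emph{$\cat$ family} if all fibers are geodesic and $\cat(\kappa)$ for a single $\kappa$. Two $\cat$ families are \emph{concordant} if they are isomorphic to the ends of a $\cat$ family over $B\times[0,1]$.
\end{definition}

Openness is the \emph{lifting property}: if $b_n\to b$, then each point of $X_b$ is a limit of points of $X_{b_n}$. With compactness, it implies that fiberwise maxima and minima of continuous functions are continuous. A unique fiberwise minimizer also depends continuously on $b$. A Hausdorff continuous map from $B$ to the compact subsets of a metric space defines a family.

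\begin{lemma}[Embedding of Families]\label{lem:embed}
Every family admits a continuous map $T\to V$ that is isometric on each fiber, and any two such maps are homotopic through such maps.
\end{lemma}
\noindent The proof is in the Appendix. It follows that $[B,\M]$ is the set of concordance classes of $\cat$ families over $B$. It also follows that a loop in $\M$ is null-homotopic if its family extends to a $\cat$ family over the disc.

\section{Latschev's Theorem up to Simple Homotopy}
Assume the hypotheses of Theorem~\ref{thm:rips} and put $\eps=\xi\beta$. For each $s\in S$ choose a corresponding point $x_s\in X$. Every point of $X$ is within $2\eps$ of some $x_s$, and
\begin{equation}\label{eq:edges}
d(x_s,x_{s'})<\beta-2\eps\ \Rightarrow\ d_S(s,s')<\beta\ \Rightarrow\ d(x_s,x_{s'})<\beta+2\eps<\Delta(X).
\end{equation}
Put $r_0=\frac34(\beta+2\eps)$. Since $\xi\leq\frac1{50}$, we have $r_0+8\eps<\beta-2\eps$.

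\subsection{Samples of a Ball}
\begin{lemma}[Contractibility]\label{lem:ball}
Let $D=\overline{\mathbb B}(o,\beta)$ for some $o\in X$. The full subcomplex $L\subset\Ri_\beta(S)$ on $\{s\mid x_s\in D\}$ is contractible.
\end{lemma}
\begin{proof}
Each point of $D$ is within $4\eps$ of some $x_s\in D$: first move it by at most $2\eps$ into $\overline{\mathbb B}(o,\beta-2\eps)$.

For a simplex $\sigma$ of $L$, let $c(\sigma)$ be the circumcenter of $\{x_s\mid s\in\sigma\}$. Choose $N$ with $r_0+8\eps+\beta/N<\beta-2\eps$. Let $c_i(\sigma)$ be the point at parameter $i/N$ on the geodesic from $c(\sigma)$ to $o$. Choose a vertex $f_i(\sigma)$ of $L$ whose point is within $4\eps$ of $c_i(\sigma)$, with $f_N$ constant.

Geodesic contraction of $D$ towards $o$ is $1$-Lipschitz. So for $\sigma\subset\sigma'$ and $|i-i'|\leq1$, Lemma~\ref{lem:jung} gives $d(c_i(\sigma),c_{i'}(\sigma'))\leq r_0+\beta/N$. By \eqref{eq:edges}, the $f_i$ are simplicial maps $\sd L\to L$, and consecutive ones are contiguous. Hence $f_0$ is null-homotopic.

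Lemma~\ref{lem:jung} also shows that $f_0(\sigma)$ is equal or adjacent to each vertex of $\sigma$. Since $L$ is a flag complex, both $f_0$ and the identity carry a simplex $\sigma_0\subset\dots\subset\sigma_k$ of $\sd L$ into the closed star of $\sigma_0$ in $L$. These stars are contractible, and passing to a subchain can only shrink the star. By the carrier lemma, $f_0$ is homotopic to the identity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rips}}
For non-empty $\sigma\subset S$ let $D_\sigma=\bigcap_{s\in\sigma}\overline{\mathbb B}(x_s,\beta)$. This convex set is either empty or a contractible ANR. It is non-empty when $\sigma$ is a simplex, by \eqref{eq:edges}, Lemma~\ref{lem:jung} and $r_0<\beta$. Consider
\[
Z=\bigcup_{\sigma\in\Ri_\beta(S)}|\sigma|\times D_\sigma\ \subset\ \Ri_\beta(S)\times X.
\]
Every non-empty intersection of these finitely many compact pieces is an ANR, so $Z$ is a compact ANR. The fiber of $Z\to\Ri_\beta(S)$ over an interior point of $|\sigma|$ is $D_\sigma$. The fiber of $Z\to X$ over $o$ is the complex of Lemma~\ref{lem:ball}. Theorem~\ref{thm:CE} gives $\Ri_\beta(S)\simeq_sZ\simeq_sX$.

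For the last assertion take $\xi=\frac1{50}$, and choose $\beta$ admissible for both spaces with $d_{GH}(X,X')<\xi\beta$. A sufficiently dense finite $S\subset X'$ is at Gromov--Hausdorff distance $<\xi\beta$ from both. \qed

\section{Almost Convex Subsets of \texorpdfstring{$\cat(0)$}{CAT(0)} Spaces}\label{S:convex}
\begin{definition}[$C$-Convexity]
Let $C>0$. A compact subset $E$ of a $\cat(0)$ space is \emph{$C$-convex} if every geodesic $\gamma$ with endpoints $p,q\in E$ satisfies
\[
\dist(\gamma(t),E)\leq C\,t(1-t)\,d(p,q)^2.
\]
\end{definition}

\subsection{The Length Metric and Its Properties}\label{S:length}
\begin{lemma}[Curvature Bound]\label{lem:curv}
Let $E$ be $C$-convex.
\begin{enumerate}[(i)]
\item If $p\in E$ is nearest to $x$, $r=d(x,p)$ and $q\in E$, then $d(x,q)^2\geq r^2+(1-2Cr)\,d(p,q)^2$.
\item If $p,q\in E$ and $d=d(p,q)\leq1/C$, then $d^L(p,q)\leq d/(1-C^2d^2/2)$.
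\item If $E$ is connected, then $(E,d^L)$ is a compact geodesic $\cat(12C^2)$ space.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\gamma$ join $p$ to $q$, and let $d=d(p,q)$. Since $d(x,\gamma(t))\geq r-Ctd^2$,
\[
r^2-2rCtd^2\leq d(x,\gamma(t))^2\leq(1-t)r^2+t\,d(x,q)^2-t(1-t)d^2.
\]
Subtract $r^2$, divide by $t$, and let $t\to0$.

(ii) Let $p,p'\in E$ be nearest to $x,x'$, at distances $r,r'$. Reshetnyak's quadruple inequality in $\cat(0)$ spaces reads
\[
d(x,p')^2+d(x',p)^2\leq r^2+r'^2+2\,d(x,x')\,d(p,p').
\]
With two applications of (i), it gives $(1-C(r+r'))\,d(p,p')\leq d(x,x')$. A geodesic of length $d$ with endpoints in $E$ stays within $Cd^2/4$ of $E$. Its nearest point projection is therefore a path of the required length.

(iii) By (ii), $d^L$ is finite and induces the original topology. Apply Theorem~\ref{thm:AB} with $A^2=12C^2$.
\end{proof}

By (i), a $C$-convex subset of $\R^m$ has reach $\geq1/(2C)$. Conversely, a compact set of reach $\geq\tau$ is $(2/\tau)$-convex (Lemma~\ref{lem:reach}).

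\begin{lemma}[Continuity of Length Metrics]\label{lem:length}
Let $\{K_b\}$ be a family of $\cat(0)$ spaces, and let $E_b\subset K_b$ be $C$-convex subsets that form a closed subfamily. The set of $b$ for which $E_b$ is connected is open and closed. Over this set, $\{(E_b,d^L)\}$ is a $\cat$ family.
\end{lemma}
\begin{proof}
Hausdorff limits of connected sets are connected. A disconnected $E_b$ splits into two closed parts at distance $\geq1/C$, by Lemma~\ref{lem:curv}(ii), and such splittings pass to limits. This proves the first claim.

It remains to show that $d^L$ is continuous. Let $(p_n,q_n)\to(p,q)$, and let $0<\eta<1/C$. Divide a shortest path from $p$ to $q$ into steps of length $<\eta$, and lift the division points. Lemma~\ref{lem:curv}(ii) gives
\[
\limsup d^L(p_n,q_n)\leq d^L(p,q)/(1-C^2\eta^2/2).
\]
So shortest paths from $p_n$ to $q_n$ can be divided into a bounded number of steps of length $<\eta$. Subsequential limits of the division points give $d^L(p,q)\leq\liminf d^L(p_n,q_n)/(1-C^2\eta^2/2)$. Let $\eta\to0$.
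\end{proof}

Each $\PR_m$ is compact \cite[4.13]{Fed}. By Lemma~\ref{lem:length}, its members with their length metrics form a $\cat$ family. The proof of Lemma~\ref{lem:embed} embeds these families in $V$ compatibly with the inclusions $\PR_m\subset\PR_{m+1}$. This defines $j\colon\PR\to\M$.

\subsection{Superlevel Sets}
A function $g$ on a $\cat(0)$ space is \emph{$\Lambda$-semiconcave} if
\[
g(\gamma(t))\geq(1-t)g(p)+tg(q)-\Lambda\,t(1-t)\,d(p,q)^2
\]
for each geodesic $\gamma$ from $p$ to $q$. A zero $p$ of $g$ is \emph{regular} if $g$ has positive right derivative along some geodesic starting at $p$.

\begin{lemma}[Regular Superlevel Sets]\label{lem:level}
Let $\{K_b\}$ be a family of $\cat(0)$ spaces. Let $g$ be continuous on the total space and $\Lambda$-semiconcave on each fiber, and suppose that each $E_b=K_b\cap\{g\geq0\}$ is non-empty.
\begin{enumerate}[(i)]
\item Suppose that there is a constant $A$ with
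\begin{equation}\label{eq:error}
\dist(p,E_b)\leq A\max\{0,-g(p)\}\qquad\text{for all $b$ and all }p\in K_b.
\end{equation}
Then the $E_b$ form a family of $A\Lambda$-convex sets.
\item If all zeros of $g$ are regular, then \eqref{eq:error} holds for some $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The convexity bound is immediate. If $p\in E_b$ is lifted to points $p_n\in K_{b_n}$, then $\dist(p_n,E_{b_n})\to0$. This gives the lifting property.

(ii) The function $\mu(p)=\max_{q\in K_b}\bigl(g(q)-g(p)-\Lambda d(p,q)^2\bigr)$ is continuous, and it is positive at regular zeros. By compactness there is $\theta>0$ with $\mu\geq\theta$ on $\{-\theta\leq g\leq0\}$. For $p$ in this set, let $\gamma$ join $p$ to a maximizing $q$. Then $g(\gamma(t))\geq g(p)+t\theta$, so $\gamma(-g(p)/\theta)\in E_b$. Thus \eqref{eq:error} holds at $p$ with $A=\max_b\diam K_b/\theta$. For this $A$ it holds trivially where $g<-\theta$.
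\end{proof}

\subsection{Collapsing Factors}
Let $\Delta^k$ be the standard simplex, with vertices $e_0,\dots,e_k$, and define the compact polyhedron
\[
\Pi_k=\{(s,\lambda)\in\Delta^k\times[0,1]^{k+1}\mid s_i(1-\lambda_i)=0\text{ for all }i\}.
\]
It contains the points $v_i=(e_i,e_i)$. Raising all $\lambda_i$ to $1$ retracts it onto $\Delta^k$, so it is contractible. The part where $\lambda_i=0$ is a copy of $\Pi_{k-1}$.

\begin{lemma}[Interpolation]\label{lem:interp}
Let $\{K_b\}$ be a family of compact convex subsets of $Y_b^0\times Y^1\times\dots\times Y^k$. Here $Y^1,\dots,Y^k$ are Euclidean spaces, and $Y^0_b$ is either a Euclidean space or the cone $C(X_b)$ of a family of geodesic $\cat(1)$ spaces. Let $g_i$ be continuous and uniformly semiconcave on the projections of the $K_b$ to the $i$th factor. Suppose that, for all $b$ and all $s\in\Delta^k$, the function $g_s=\sum s_ig_i$ takes a positive value on $K_b$ and has only regular zeros there. Then the sets
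\[
E_b(s,\lambda)=\{(\lambda_0y^0,\dots,\lambda_ky^k)\mid y\in K_b,\ g_s(y)\geq0\}
\]
form a family of $C$-convex sets over $B\times\Pi_k$, for some $C$.
\end{lemma}
\begin{proof}
Scaling by $\lambda$ is continuous in all variables and maps geodesics to geodesics. So the images of the $K_b$ form a family of convex sets over $B\times\Pi_k$. The function $g_s$ involves only factors with $\lambda_i=1$. It therefore descends to these images, where it is still continuous and uniformly semiconcave, and its zeros are still regular. Apply Lemma~\ref{lem:level}.
\end{proof}

\section{Euclidean Models of Spaces with Curvature \texorpdfstring{$\leq\kappa$}{at most kappa}}
In this section $\{X_b\}$ is a family of geodesic $\cat(1)$ spaces with total space $T$. The closed unit balls $Y_b\subset C(X_b)$ around the tips form a family of $\cat(0)$ spaces. Inequalities between vectors are understood coordinatewise.

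\subsection{Frames}
For $a\colon T\to\R^m$ we write $\hat a(rx)=r\,a(x)$.

\begin{definition}[Frame and Model]
A \emph{frame} $(a,R,g)$ consists of
\begin{enumerate}[(a)]
\item a continuous map $a\colon T\to\R^m$ such that each $\hat a_i$ is concave on each $C(X_b)$;
\item a number $R\geq\max_{i,x}|a_i(x)|$;
\item a smooth convex function $g\colon\R^m\to\R$ with positive partial derivatives, such that $g(0)<0<g(a(x))$ for all $x\in T$.
\end{enumerate}
Its \emph{model} consists of the sets
\[
U_b=\{z\in\R^m\mid g(z)\geq0,\text{ and }-R\leq z\leq\hat a(y)\text{ for some }y\in Y_b\}.
\]
\end{definition}

\begin{lemma}[Existence of Frames]\label{lem:frames}
Every family of geodesic $\cat(1)$ spaces has a frame.
\end{lemma}
\begin{proof}
Fix $x_0\in X_{b_0}$, and extend $d_C(\,\cdot\,,x_0)^2$ from $X_{b_0}$ to a continuous function $h$ on $T$. The function
\[
y\mapsto\max_{x\in X_b}\bigl(d_C(y,x)^2-h(x)\bigr)
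\]
is strictly convex on $Y_b$, so it has a unique minimizer $y(b)$, which is continuous in $b$. Over $b_0$ the function vanishes at $x_0$ and is at least $d_C(y,x_0)^2$. Hence $y(b_0)=x_0$. Thus $x\mapsto\langle x,y(b)\rangle$ satisfies (a) and equals $1$ at $x_0$.

By compactness, finitely many such functions $a_1,\dots,a_m$ satisfy $\max_ia_i>\frac12$ on $T$. Take $g(z)=\sum_ie^{Lz_i}-m-1$, where $e^{L/2}>m+1$.
\end{proof}

\subsection{Deformation to the Model}
\begin{proposition}[Standard Concordance]\label{prop:model}
\leavevmode
\begin{enumerate}[(i)]
\item The model of a frame is a continuous map $U\colon B\to\PR$. There is a concordance from $\{X_b\}$ to $\{(U_b,d^L)\}$ whose construction commutes with restriction of the base. We call it the standard concordance.
\item The models of two frames are homotopic in $\PR$. The homotopy can be chosen so that, together with the two standard concordances, it bounds a $\cat$ family over $B\times D^2$.
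\end{enumerate}
\end{proposition}
\begin{proof}
Take frames $(a^i,R_i,g_i)$ for $1\leq i\leq k$, where $k$ is $1$ or $2$. Put $g_0(y)=|y|^2-\frac14$ and
\[
K_b=\{(y,z^1,\dots,z^k)\mid y\in Y_b,\ -R_i\leq z^i\leq\hat a^i(y)\text{ for }1\leq i\leq k\}.
\]
These sets are convex because the $\hat a^i$ are concave. They form a family: to lift a point, lift $y$ to $y_n$ and replace $z^i$ by $\min\{z^i,\hat a^i(y_n)\}$. The functions $g_i$ are uniformly semiconcave, by \eqref{eq:norm} for $i=0$ and by smoothness otherwise. The function $g_s$ is positive at every point $(x,a^1(x),\dots,a^k(x))$ with $x\in X_b$.

\smallskip
\noindent{\bf Regularity.\ } Let $p=(rx,z^1,\dots,z^k)$ be a zero of $g_s$. Suppose that $z^i\neq r\,a^i(x)$ for some $i\geq1$ with $s_i>0$. Then a coordinate of $z^i$ can be raised within $K_b$, and $g_s$ has positive derivative in that direction.

Otherwise consider the convex function
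\[
\varphi(t)=s_0(t^2-\tfrac14)+\sum_{i\geq1}s_i\,g_i(t\,a^i(x)).
\]
It satisfies $\varphi(0)<0=\varphi(r)<\varphi(1)$. Hence $0<r<1$ and $\varphi'(r)>0$. Along the geodesic from $p$ to $(x,a^1(x),\dots,a^k(x))$, the function $g_s$ equals $\varphi(r+t(1-r))$. So $p$ is regular.

\smallskip
\noindent{\bf The family.\ } Lemma~\ref{lem:interp} now gives a family $E_b(s,\lambda)$ of $C$-convex sets over $B\times\Pi_k$. Its fiber at $v_0$ is the annulus $\{\frac12\leq|y|\leq1\}\subset C(X_b)$, which is connected. By Lemma~\ref{lem:length}, all fibers are connected, and their length metrics form a $\cat$ family. For $i\geq1$, the fiber at $v_i$ is the model of the $i$th frame. Where $\lambda_0=0$, the fibers lie in a Euclidean space and define a continuous map to $\PR$.

\smallskip
\noindent{\bf The annulus.\ } For $c\in[\frac14,1]$, the function $|y|^2-c$ on $Y_b$ satisfies \eqref{eq:error} with $A=2$. So the annuli $\{c\leq|y|^2\leq1\}$, with their length metrics, form a $\cat$ family. At $c=1$ we obtain the unit sphere of $C(X_b)$, whose length metric is the metric of $X_b$.

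\smallskip
For (i), take $k=1$. Follow the annuli from $c=1$ to $c=\frac14$, and then a fixed path from $v_0$ to $v_1$ in $\Pi_1$.

For (ii), take $k=2$. The two standard concordances share the annuli, and then run in $\{\lambda_2=0\}$ and $\{\lambda_1=0\}$ respectively. Join $v_1$ to $v_2$ in $\{\lambda_0=0\}$. The resulting triangle bounds a disc in the contractible space $\Pi_2$. Finally, a path of Euclidean rotations moves the second model to the first coordinates, without changing its length metric.
\end{proof}

\subsection{The Model of a Set of Positive Reach}
The next result shows that the construction loses no information about Euclidean families.

\begin{proposition}[Recovery of Euclidean Families]\label{prop:recover}
Let $X\colon B\to\PR$ be a family of $\frac14$-convex subsets of $\R^n$. Then $\{(X_b,d^L)\}$ is a family of $\cat(1)$ spaces, and its models are homotopic to $X$ in $\PR$.
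\end{proposition}
\begin{proof}
The first claim follows from Lemmas~\ref{lem:curv} and~\ref{lem:length}. By Proposition~\ref{prop:model}(ii), it is enough to treat one frame.

\smallskip
\noindent{\bf A quadratic frame.\ } We claim that $a_q(x)=1-|x-q|^2$ has a concave extension $\hat a_q$, for every $q\in\R^n$. Let $\gamma$ be a unit speed geodesic of $(X_b,d^L)$. For small $h$, Lemma~\ref{lem:curv}(ii) gives $|\gamma(t+h)-\gamma(t-h)|\geq2h(1-h^2/8)$. By the parallelogram law, $|\gamma(t+h)+\gamma(t-h)-2\gamma(t)|\leq h^2$. So $\gamma$ is $C^{1,1}$ with $|\gamma''|\leq1$, and $f=a_q\circ\gamma$ satisfies
\[
f''+f=-1-2\langle\gamma-q,\gamma''\rangle-|\gamma-q|^2\leq-(|\gamma-q|-1)^2\leq0
\]
almost everywhere. This is concavity of $\hat a_q$ on flat sectors. If $d^L(x,x')\geq\pi$, then $|x-x'|\geq2$ by Lemma~\ref{lem:curv}(ii), so $a_q(x)+a_q(x')\leq0$. This is concavity along geodesics through the tip, and the claim follows.

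Choose a finite $\frac12$-net $q_1,\dots,q_m$ in $\bigcup_bX_b$, and put $a=(a_{q_1},\dots,a_{q_m})$. Complete it to a frame $(a,R,g)$ as in Lemma~\ref{lem:frames}, with model $U$.

\smallskip
\noindent{\bf Linearization.\ } On $\R\times\R^n\times\R$ define
\[
\iota(x)=(1,x,|x|^2),\qquad\ell_q(r,u,v)=r(1-|q|^2)+2\langle u,q\rangle-v.
\]
Then $\ell_q\circ\iota=a_q$. Put $\ell=(\ell_{q_1},\dots,\ell_{q_m})$, and let $\Omega_b$ be the convex hull of $\{0\}\cup\iota(X_b)$. Each $w\in\Omega_b$ has the form
\begin{equation}\label{eq:w}
w=r\,(1,p,|p|^2+\nu),\qquad 0\leq r\leq1,
\end{equation}
where $p$ and $\nu$ are the mean and variance of a probability measure on $X_b$. Since $\ell_q(w)=r(1-\nu-|p-q|^2)$, the function
\[
G(w)=\max\{0,\sup\nolimits_q\ell_q(w)\}=r\max\{0,1-\nu\}
\]
is convex. Its square is convex with differential $2G(w)\ell_p$. This differential is homogeneous of degree one and locally Lipschitz for $r>0$. It is therefore Lipschitz on a cone $\{|u|,|v|\leq Mr\}$ containing all the $\Omega_b$, and $G^2$ is uniformly semiconcave there.

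Consider the family of Euclidean convex sets
\[
K_b=\{(w,z)\mid w\in\Omega_b,\ -R\leq z\leq\ell(w)\}.
\]
Its projection to $\R^m$ equals $K_b'=\{z\mid-R\leq z\leq\hat a(y)\text{ for some }y\in Y_b\}$. Indeed, $\hat a(rx)=\ell(r\iota(x))$ gives one inclusion. For the other, $K'_b$ is convex and contains $0$ and $a(X_b)$, so it contains $\ell(\Omega_b)$.

\smallskip
\noindent{\bf Regularity.\ } We apply Lemma~\ref{lem:interp} to $K_b$, with $g_0=G^2-\frac9{16}$ and $g_1=g$. For $s\in\Delta^1$ put $F=s_0g_0+s_1g\circ\ell$. This is a convex $C^1$ function on $\Omega_b$, negative at $0$ and positive on $\iota(X_b)$.

Suppose that $(w,z)$ is a zero of $g_s$ that is not regular. Then $z=\ell(w)$ or $s_1=0$, so $F(w)=0$. Moving towards the points $(w',\ell(w'))$ shows that $w$ maximizes the linear form $dF_w$ on $\Omega_b$. The maximum is positive, since $dF_w(w)\geq F(w)-F(0)>0$. The form $dF_w$ is a non-negative combination of forms $\ell_q$. Hence
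\[
dF_w(\iota(x))=\alpha\,(1-\tau-|x-\bar q|^2)
\]
for some $\alpha>0$, $\tau\geq0$ and $\bar q\in\R^n$. Positivity of the maximum forces $\dist(\bar q,X_b)<1$. So $\bar q$ has a unique nearest point $x\in X_b$, and $\iota(x)$ is the only maximizer of $dF_w$ on $\Omega_b$. Thus $w=\iota(x)$ and $F(w)>0$, a contradiction.

By Lemmas~\ref{lem:interp} and~\ref{lem:length}, $U$ is homotopic in $\PR$ to the family $\Omega_b\cap\{G\geq\frac34\}$.

\smallskip
\noindent{\bf Raising the level.\ } We show that $G^2-c^2$ satisfies \eqref{eq:error} on $\Omega_b$, uniformly for $c\in[\frac34,1]$. This is clear where $G<\frac12$. So let $w$ be as in \eqref{eq:w}, with $\frac12\leq G<c$, where $G=G(w)$. Then $\nu\leq1-G\leq\frac12$ and $1-r\leq1-G$.

Let $x\in X_b$ be nearest to $p$, and put $\delta=|x-p|$. Clearly $\delta^2\leq\nu$. Averaging Lemma~\ref{lem:curv}(i) over the measure gives
\[
\nu\geq\delta^2+(1-\delta/2)(\nu+\delta^2),
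\]
whence $\delta\leq(\nu+\delta^2)/4\leq\nu$. It follows that $|\iota(x)-w|\leq M'(1-G)$ for a uniform constant $M'$, and that $\delta^2\leq(1-G)/2$. Therefore
\[
G\bigl(w+t(\iota(x)-w)\bigr)\geq\ell_p\bigl(w+t(\iota(x)-w)\bigr)=G+t(1-\delta^2-G)\geq G+\tfrac t2(1-G).
\]
Since also $G(\iota(x))=1$, the point with $t=\min\{1,2(c-G)/(1-G)\}$ lies in $\{G\geq c\}$. Its distance from $w$ is at most $2M'(c-G)\leq2M'(c^2-G^2)$, as required.

By Lemma~\ref{lem:level}(i), letting $c$ increase to $1$ gives a homotopy in $\PR$. It ends at $\Omega_b\cap\{G=1\}=\iota(X_b)$. Finally, the maps $x\mapsto(t,x,t|x|^2)$, for $0\leq t\leq1$, do not decrease distances and have uniformly bounded first and second derivatives on bounded sets. So the images of the $X_b$ are $C$-convex for a single $C$. This homotopy, followed by a rotation, leads to $X$.
\end{proof}

\section{The Homotopy Type of the Moduli Space}
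\subsection{Proof of Theorem \ref{thm:main}}
\leavevmode

\noindent{\bf Surjectivity.\ } After a dilation, a map $B\to\M$ is a family of $\cat(1)$ spaces. By Lemma~\ref{lem:frames} and Proposition~\ref{prop:model}(i), it is concordant to a family coming from $\PR$.

\smallskip
\noindent{\bf Injectivity.\ } Suppose that $X,X'\colon B\to\PR$ give concordant families. After a dilation, we may assume that their members are $\frac14$-convex and that the concordance consists of $\cat(1)$ spaces. Choose a frame for the concordance. Its model is a homotopy in $\PR$ from a model of $X$ to a model of $X'$. By Proposition~\ref{prop:recover}, $X$ and $X'$ are homotopic.

\smallskip
\noindent{\bf Fundamental groups.\ } Fix $X_0\in\M_1$ and a frame of $X_0$, with model $U_0$. By Lemma~\ref{lem:embed}, there is a path $\tau$ from $X_0$ to $j(U_0)$ whose family is the standard concordance, made constant near its ends.

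Let $\gamma$ be a loop in $\M_1$ based at $X_0$. Choose a frame for $\gamma$, and let $u$ be the loop of models. Over the base point we now have two frames. Proposition~\ref{prop:model}(ii) gives a path $e$ in $\PR$ from $U_0$ to the base point of $u$, together with a $\cat$ family over a triangle. Regard the standard concordance of $\gamma$ as a family over a square, and glue a copy of the triangle to each vertical side. The result extends the family of the loop
\[
\gamma\cdot\tau\cdot j(e\,u^{-1}e^{-1})\cdot\tau^{-1}
\]
over a disc. Hence $[\tau^{-1}\gamma\,\tau]=j_*[e\,u\,e^{-1}]$. Since $\tau$ does not depend on $\gamma$, the map $j_*\colon\pi_1(\PR,U_0)\to\pi_1(\M,j(U_0))$ is onto.

\smallskip
\noindent{\bf Weak equivalence.\ } The map $j$ is bijective on components and on free homotopy classes of spheres. A sphere that is freely null-homotopic is null-homotopic, so $j_*$ is injective on every $\pi_k$. Each class in $\pi_k(\M)$ is a $\pi_1(\M)$-translate of a class from $\pi_k(\PR)$. Since $j_*$ is onto on $\pi_1$, it is onto on $\pi_k$. \qed

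\subsection{Smooth Domains}
Let $\D_m$ be the space of compact connected smooth domains in $\R^m$, with the $C^\infty$ topology. The following lemma is proved in the Appendix.

\begin{lemma}[Tubes]\label{lem:tubes}
A map $X\colon B\to\PR$ whose members lie in $\R^m$ is homotopic, through such maps, to a continuous map $W\colon B\to\D_m$ such that $X_b$ is a deformation retract of $W_b$. If $X$ restricts to a continuous map $B'\to\D_m$ on a closed set $B'$, then the homotopy restricts to a homotopy in $\D_m$.
\end{lemma}

Thus $\D_m$ is weakly equivalent to the part of $\PR$ lying in $\R^m$. Put $J=[-1,1]$. The sets $W\times tJ$ show that increasing $m$ corresponds to the stabilization $W\mapsto W\times J$, with corners rounded. By Theorem~\ref{thm:main}, there is a weak equivalence
\begin{equation}\label{eq:hocolim}
\M\simeq\operatorname*{hocolim}_m\D_m.
\end{equation}

\subsection{Proofs of Theorems \ref{thm:components} and \ref{thm:K}}
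\begin{proof}[Proof of Theorem \ref{thm:components}]
Along a path of $\cat(K)$ spaces with $K>0$, the quantity \eqref{eq:Delta}, computed with $K$, is $\pi/(4\sqrt K)$. By Theorem~\ref{thm:rips}, the simple homotopy type is constant along the path.

Conversely, let $X\simeq_sX'$. By \eqref{eq:hocolim}, these spaces are joined in $\M$ to smooth domains $W,W'\subset\R^n$. By the first part, there is a simple homotopy equivalence $f\colon W\to W'$.

We finish with the classical argument for uniqueness of thickenings. Let $m$ be large, and let $N'$ be a tube around $W'$ in $\R^m$. By general position, $f$ is homotopic to an embedding $W\to\operatorname{int}N'$, and this embedding is isotopic in $\R^m$ to the inclusion. After an ambient isotopy of $N'$, its interior therefore contains a thin tube $N$ around $W$, and $N\subset N'$ is a simple homotopy equivalence. As $m-n\geq3$, the spaces $\partial N$, $\partial N'$ and $N'\setminus\operatorname{int}N$ all map isomorphically to $N'$ on $\pi_1$. By excision and duality, $N'\setminus\operatorname{int}N$ is an $s$-cobordism, hence a product. So $N$ and $N'$ are isotopic, and $X,X'$ are joined by a path in $\M$. Such a path lies in some $\M_K$ and is Gromov--Hausdorff continuous.
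\end{proof}

For a compact smooth manifold $N$, let $H(N)$ be the classifying space for bundles of smooth $h$-cobordisms on $N$, and let $\mathcal H(N)=\operatorname{colim}_kH(N\times J^k)$. We use three known facts.
\begin{enumerate}[(1)]
\item There is a natural equivalence $\mathcal H(N)\simeq\Omega\Wh(N)$ \cite{WJR}.
\item The connectivity of $H(N)\to\mathcal H(N)$ tends to infinity with $\dim N$ \cite{Igu}.
\item The connectivity of $\Wh(f)$ tends to infinity with that of the map $f$ \cite{Wal78}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:K}]
Choose a smooth domain $N\subset\R^n$ homotopy equivalent to $X$, and put $N_m=N\times J^{m-n}$ with corners rounded. Consider the components of $\D_m$ consisting of domains homotopy equivalent to $X$. Over them, the tautological bundle is classified as a fibration by a map to $B\hAut(X)$, compatibly with stabilization. The homotopy fiber is the space $\mathscr F_m$ of pairs $(W,f)$, where $f\colon N\to\operatorname{int}W$ is a homotopy equivalence. By \eqref{eq:hocolim}, it remains to identify $\operatorname{hocolim}\mathscr F_m$.

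Let $\mathscr N_m$ be the space of domains $W$ that contain $N_m$ in their interior as a deformation retract. The connectivity of $\mathscr N_m\to\mathscr F_m$ tends to infinity with $m$. Indeed, in a range of dimensions growing with $m$, general position allows us to take $f$ to be an embedding, and shows that the space of embeddings $N\to\R^m$ has trivial homotopy groups. Isotopy extension then makes $f$ the inclusion, and uniqueness of tubular neighborhoods places $N_m$ inside $W$.

After three stabilizations, $\partial W\to W$ is an isomorphism on $\pi_1$, and $W\setminus\operatorname{int}N_m$ is an $h$-cobordism on $\partial N_m$. So only the components of $\mathscr N_m$ with this property matter in the limit.

Conversely, for $m\geq6$ every $h$-cobordism $Z$ on $\partial N_m$ is invertible. Hence $N_m\subset N_m\cup Z$ has an inverse up to isotopy of embeddings. The space of embeddings $N_m\cup Z\to\R^m$ that extend the inclusion of $N_m$ is therefore weakly contractible. Dividing by the diffeomorphisms that fix $N_m$, we see that the above components of $\mathscr N_m$ form a model of $H(\partial N_m)$.

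Under this identification, $W\mapsto W\times J$ is the stabilization $H(\partial N_m)\to H(\partial N_m\times J)$, followed by the map induced by $\partial N_m\times J\subset\partial N_{m+1}$. The projection $\partial N_m\to N$ is $(m-n-1)$-connected. Facts (1)--(3) now give
\[
\operatorname{hocolim}\mathscr F_m\simeq\operatorname{hocolim}H(\partial N_m)\simeq\Omega\Wh(X).
\]

If $X$ is contractible, so is $B\hAut(X)$. The groups $\pi_k\Wh(*)$ vanish for $k\leq2$, and are $\Z/2$, $0$, $\Z$ for $k=3,4,5$ \cite{Rog02,Rog03}. They have rank one for $k=5,9,13,\dots$, and rank zero otherwise \cite{Wal78}. This gives the stated values.
\end{proof}

\section{More on Families and Bundles}
The space $\M_0$ of $\cat(0)$ spaces is contractible, by dilation to a point. By Theorem~\ref{thm:components}, each contractible member of $\M_1$ can be deformed into $\M_0$ with curvature bounded above. Theorem~\ref{thm:K} shows that this cannot be done continuously in families over $S^2$, or over $S^{4i}$ for any $i\geq1$. Corollary~\ref{cor:bundle} gives a related obstruction to the existence of fiberwise metrics.

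\begin{proof}[Proof of Corollary \ref{cor:bundle}]
A surjective Hurewicz fibration over a finite complex is an open map, so the fibers form a $\cat$ family. Rescale them to be $\cat(1)$, choose a frame, and let $W$ be the smoothing of its model $U$ given by Lemma~\ref{lem:tubes}. In the proof of Proposition~\ref{prop:model}, the fiber at $s=e_1$, $\lambda=(1,1)$ is the ANR
\[
E_b=\{(y,z)\mid y\in Y_b,\ -R\leq z\leq\hat a(y),\ g(z)\geq0\}.
\]
On it $y\neq0$. Raising $z$ to $\hat a(y)$, and then moving radially, retracts $E_b$ by deformation onto $\{(x,a(x))\mid x\in X_b\}$. The projection $E_b\to U_b$ has convex fibers, so it is a homotopy equivalence by Theorem~\ref{thm:CE}. Thus $a$ is a map over $B$ that restricts to homotopy equivalences $X_b\to W_b$. By Dold's theorem it is a fiber homotopy equivalence.

Klein and Williams \cite[Theorem G]{KW} give a bundle of compact topological manifolds over $S^3$, with fiber homotopy equivalent to $S^3$, that is not fiber homotopy equivalent to any bundle of compact smooth manifolds. Multiply its fiber by $D^6$. By the first part, the resulting bundle has no fiberwise $\cat(\kappa)$ metric. Its fiber has $H^4(\,\cdot\,;\Z/2)=0$, so it is triangulable \cite{KS}. The barycentric subdivision of a triangulation is a flag complex, and hence carries a $\cat(1)$ metric.
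\end{proof}

\appendix
\section{Additional Proofs}
\begin{proof}[Proof of Lemma \ref{lem:embed}]
Choose a continuous map $e\colon T\to Q$ that is injective on fibers. By Tietze's theorem there is a continuous $h\colon T\times Q\to\R$ with $h(x,e(x'))=d(x,x')$ whenever $x,x'$ lie in the same fiber. For $x\in X_b$ put
\[
\Phi(x)(\omega)=\min_{x'\in X_b}\bigl(d(x,x')+h(x',\omega)\bigr).
\]
This is jointly continuous, so $\Phi\colon T\to V$ is continuous. It is $1$-Lipschitz on fibers, and $\Phi(x)(e(x''))=d(x,x'')$ for $x''\in X_b$. Hence it is isometric on fibers. For the families over $\PR_m$, take $e$ to be the inclusion $\R^m\subset[-\infty,\infty]^{\mathbb N}\cong Q$, and extend $h$ inductively in $m$. The resulting maps are compatible.

Now let $\Phi_0,\Phi_1$ be two such maps, and write $Q=[0,1]\times Q'$, with first coordinate $u$. Deform the identity of $[0,1]$ through surjections to $u\mapsto\min\{3u,1\}$, and precompose. This deforms $\Phi_0$ to a map that remains isometric when functions are restricted to $\{u\leq\frac13\}$. Deform $\Phi_1$ in the same way, using $\{u\geq\frac23\}$. Choose a path of continuous functions $\chi_t\colon[0,1]\to[0,1]$ from $0$ to $1$, each of which either vanishes on $[0,\frac13]$ or equals $1$ on $[\frac23,1]$. Then $(1-\chi_t(u))\Phi_0+\chi_t(u)\Phi_1$ is isometric on fibers for all $t$.
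\end{proof}

\begin{lemma}[Reach and Convexity]\label{lem:reach}
A compact set $E\subset\R^m$ of reach $\geq\tau$ is $(2/\tau)$-convex.
\end{lemma}
\begin{proof}
Let $p,q\in E$, $d=|p-q|$, $x=(1-t)p+tq$ and $\delta=\dist(x,E)$. Then $\delta\leq2t(1-t)d$, which suffices if $d\geq\tau$. Otherwise $\delta<\tau/2$. Let $x'\in E$ be nearest to $x$. By \cite[4.8(7)]{Fed}, $\langle y-x',x-x'\rangle\leq\delta|y-x'|^2/(2\tau)$ for $y\in E$. Averaging over $y=p,q$ with weights $1-t,t$ gives $\delta^2\leq\delta\,(t(1-t)d^2+\delta^2)/(2\tau)$. Hence $\delta\leq t(1-t)d^2/\tau$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tubes}]
Let all $X_b$ have reach $\geq4r$. Their closed $t$-neighborhoods, for $0\leq t\leq r$, have reach $\geq3r$ \cite[4.9]{Fed}. They form the first part of the homotopy.

Let $\chi$ be smooth and non-decreasing, equal to the identity on $[0,4r^2]$ and constant on $[9r^2,\infty)$. Put $f_b=\chi(\dist(\,\cdot\,,X_b)^2)$. By \cite[4.8]{Fed}, the gradients $\nabla f_b$ are uniformly Lipschitz, and they have norm $2r$ on $\{f_b=r^2\}$. Let $f_{b,\eta}$ be the mollification of $f_b$ at scale $\eta$, with $f_{b,0}=f_b$. It converges to $f_b$ in $C^1$, uniformly in $b$, and has the same Lipschitz bound on its gradient.

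Apply Lemma~\ref{lem:level} to $r^2-f_{b,\eta}$ on a large ball. For small $\eta_0$, the sets $\{f_{b,\eta}\leq r^2\}$ with $0\leq\eta\leq\eta_0$ form the second part of the homotopy. It ends at smooth domains $W_b$ that vary continuously in the $C^\infty$ topology. By $C^1$-closeness, each normal segment of length $2r$ from $X_b$ crosses $\partial W_b$ exactly once. So $W_b$ retracts onto $X_b$ along these segments.

Over $B'$, the neighborhoods are smooth domains and $f_b$ is smooth near the level $r^2$. Both parts of the homotopy are therefore continuous in the $C^\infty$ topology there.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB06} S.~Alexander and R.~Bishop, \emph{Gauss equation and injectivity radii for subspaces in spaces of curvature bounded above}, Geom. Dedicata 117 (2006).
\bibitem{AB10} S.~Alexander and R.~Bishop, \emph{Extrinsic curvature of semiconvex subspaces in Alexandrov geometry}, Ann. Global Anal. Geom. 37 (2010).
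\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{Cha} T.~Chapman, \emph{Lectures on Hilbert cube manifolds}, CBMS 28, AMS, 1976.
\bibitem{DFW} A.~Dranishnikov, S.~Ferry and S.~Weinberger, \emph{An infinite-dimensional phenomenon in finite-dimensional metric topology}, Camb. J. Math. 8 (2020).
\bibitem{DWW} W.~Dwyer, M.~Weiss and B.~Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. 190 (2003).
\bibitem{Fed} H.~Federer, \emph{Curvature measures}, Trans. Amer. Math. Soc. 93 (1959).
\bibitem{Fer} S.~Ferry, \emph{The homeomorphism group of a compact Hilbert cube manifold is an ANR}, Ann. of Math. 106 (1977).
\bibitem{Hat} A.~Hatcher, \emph{Higher simple homotopy theory}, Ann. of Math. 102 (1975).
\bibitem{Hau} J.-C.~Hausmann, \emph{On the Vietoris--Rips complexes and a cohomology theory for metric spaces}, Ann. of Math. Stud. 138, 1995.
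\bibitem{Igu} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory 2 (1988).
\bibitem{KS} R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, 1977.
\bibitem{KW} J.~Klein and B.~Williams, \emph{The refined transfer, bundle structures and algebraic $K$-theory}, J. Topol. 2 (2009); arXiv:0707.0250.
\bibitem{Kom} R.~Komendarczyk, \emph{Homotopy stability and Vietoris--Rips reconstruction for spaces with centers}, arXiv:2612.46767.
\bibitem{KMT} R.~Komendarczyk, S.~Majhi and W.~Tran, \emph{Topological stability and Latschev-type reconstruction theorems for spaces of curvature bounded above}, arXiv:2406.04259.
\bibitem{Kra} L.~Kramer, \emph{On the local structure and the homology of $\cat(\kappa)$ spaces and Euclidean buildings}, Adv. Geom. 11 (2011).
\bibitem{LS} U.~Lang and V.~Schroeder, \emph{Jung's theorem for Alexandrov spaces of curvature bounded above}, Ann. Global Anal. Geom. 15 (1997).
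\bibitem{Lat} J.~Latschev, \emph{Vietoris--Rips complexes of metric spaces near a closed Riemannian manifold}, Arch. Math. 77 (2001).
\bibitem{Lyt} A.~Lytchak, \emph{On the geometry of subsets of positive reach}, Manuscripta Math. 115 (2004).
\bibitem{LN} A.~Lytchak and K.~Nagano, \emph{Topological regularity of spaces with an upper curvature bound}, J. Eur. Math. Soc. 24 (2022).
\bibitem{Maj} S.~Majhi, \emph{Demystifying Latschev's theorem: manifold reconstruction from noisy data}, Proc. SoCG 2024.
\bibitem{MN} A.~Mondino and D.~Navarro, \emph{Moduli spaces of compact $\mathrm{RCD}(0,N)$-structures}, arXiv:2202.00544.
\bibitem{OW} S.~Oudot and L.~Waas, \emph{Function-Rips complexes in persistent homotopy theory: stability and persistent Latschev theorems}, arXiv:2603.23460.
\bibitem{Pet} P.~Petersen, \emph{A finiteness theorem for metric spaces}, J. Differential Geom. 31 (1990).
\bibitem{Rog02} J.~Rognes, \emph{Two-primary algebraic $K$-theory of pointed spaces}, Topology 41 (2002).
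\bibitem{Rog03} J.~Rognes, \emph{The smooth Whitehead spectrum of a point at odd regular primes}, Geom. Topol. 7 (2003).
\bibitem{Wal78} F.~Waldhausen, \emph{Algebraic $K$-theory of topological spaces I}, Proc. Sympos. Pure Math. 32, 1978.
\bibitem{Wal82} F.~Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, CMS Conf. Proc. 2, 1982.
\bibitem{WJR} F.~Waldhausen, B.~Jahren and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Stud. 186, 2013.
\end{thebibliography}
\end{document}
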